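\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Elliptic Curves of Rank Seven]{Infinitely Many Elliptic Curves of Rank Seven over the Rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}

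\begin{abstract}
We prove that infinitely many elliptic curves $E/\Q$ satisfy
$$\rank E(\Q)=7.$$
This extends work of Zywina (2026), who treated the ranks up to $4$. More precisely, we find $\gg H^{1/12}\log^{-12}(H)$ such curves of height at most $H$, with distinct $j$-invariants and with $\Sha(E)[2]=0$. We also find infinitely many curves whose $2^\infty$-Selmer corank is exactly $8$. The curves are fibres of an explicit elliptic K3 surface whose twelve singular fibres are all rational. We select them using the Green--Tao--Ziegler theorem, together with two sets of auxiliary primes which remove the Selmer classes that do not come from sections.
\end{abstract}

\maketitle

\section{Introduction}

Which integers are the rank of infinitely many elliptic curves over $\Q$? The heuristic of Park, Poonen, Voight and Wood \cite{PPVW} predicts that every $r\le 20$ is. Lower bounds on the rank can be obtained by specializing a family, and in this way Elkies \cite{El} found infinitely many curves of rank at least $19$. Matching upper bounds are much harder, and until Zywina \cite{Z1} settled the case $r=2$ in 2025, only $r=0$ and $r=1$ were known. The recent progress rests on two ingredients:
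\begin{itemize}
\item[1.] An elliptic surface of rank $r$ with a $2$-torsion section, whose discriminant is a product of linear forms.
\item[2.] A theorem on prime values of those forms, which produces fibres with known bad primes. Such theorems come from the Gowers uniformity of the primes, established by Green, Tao and Ziegler \cite{GT1,GT2,GTZ} and, over number fields, by Kai \cite{Ka}.
\end{itemize}
Combining them with descent, Zywina \cite{Z2} obtained the following.

\begin{theorem}[Zywina]\label{zywina}
Let $K$ be a number field and $0\le r\le 4$. There are infinitely many elliptic curves over $K$ of rank exactly $r$, with distinct $j$-invariants.
\end{theorem}

\begin{remark}
The case $r=0$ is due to Mazur and Rubin \cite{MR}, and $r=1$ was also proved by Koymans and Pagano \cite{KP}. More recently, Savoie \cite{Sa} obtained ranks $4$ and $6$ over $\Q(i)$ with $j=1728$, and Achenjang and Woo \cite{AW} obtained rank $2$ in a family of quadratic twists over $\Q$.
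\end{remark}

Our main result reaches rank $7$ over $\Q$.

\begin{theorem}\label{main}
For all large $H$, there are $\gg H^{1/12}\log^{-12}(H)$ elliptic curves
$$E\colon y^2=x^3+ax^2+bx,\qquad a,b\in\Z,\quad \max(|a|^6,|b|^3)\le H,$$
with distinct $j$-invariants, such that $\rank E(\Q)=7$ and $\Sha(E)[2]=0$.
\end{theorem}

The curves are members of the family
\begin{equation}\label{family}
y^2=x^3+91205\,\alpha(u,v)\,x^2+38038^2\,\alpha(u,v)\beta(u,v)\,x,
\end{equation}
where
$$\alpha=(u^2-v^2)(391^2u^2-27^2v^2),\qquad \beta=(17^2u^2-v^2)(23^2u^2-27^2v^2).$$

The bound $r\le4$ in Theorem \ref{zywina} has a geometric cause, explained in \cite[\S2]{Z2}. The argument there requires the generic rank to equal the degree of the conductor minus $4$. This forces geometric genus zero, and a rational elliptic surface with a $2$-torsion section has rank at most $4$. The family \eqref{family} is a K3 surface, with four fibres of each of the types $\mathrm{I}_1$, $\mathrm{I}_2$ and $\mathrm{III}$. Its conductor has degree $16$, so the geometric bound is $12$, whereas its rank is $7$. We therefore have two tasks: to construct a surface with this many sections and only rational singular fibres, and to remove the five surplus classes from the descent.

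\subsection{Strategy and Relation to Earlier Work}
Consider $y^2=x(x^2+ax+b)$, where $a$ and $b$ are binary forms, and suppose that $b$ and $c=a^2-4b$ split into distinct linear factors. Descent by $2$-isogeny involves one Selmer group made of divisors of $b$, and another made of divisors of $c$. Let $G$ consist of the factors of $b$ of even degree which take a single square class on the zeros of $c$ that are not zeros of $b$, and define $G'$ symmetrically. We show in Theorem \ref{selmer} that many fibres have rank at most
$$\dim G+\dim G'-2.$$
For \eqref{family}, a short table of values shows that this is at most $7$.

The proof uses two finite sets $T$ and $T'$ of auxiliary primes, which are made to divide $c$ and $b$ respectively. The local conditions at $T$ force the first Selmer group into $G$, up to a product of primes from $T'$. Quadratic reciprocity turns any surviving product into a linear relation among the conditions imposed by $T'$ on the second Selmer group. We choose those conditions to be independent, so no product survives. The same argument applies with $T$ and $T'$ exchanged. In particular, we never need the Legendre symbols between the large primes supplied by the Green--Tao--Ziegler theorem.

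Several of these ideas have a history. Descent on fibres with prime-valued discriminant factors, and groups like $G$, go back to Swinnerton-Dyer's method; compare Condition (D) of Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer \cite{CSS}. Harpaz, Skorobogatov and Wittenberg \cite{HSW} used the Green--Tao--Ziegler theorem in place of Schinzel's hypothesis in fibration arguments. Auxiliary primes are used to shrink Selmer groups in \cite{MR,KP,Z2}. The closest work is \cite{Z2}, whose hypotheses amount, in our setting, to asking that every factor of even degree come from a section.

\subsection{Remark on the Origin of the Surface}
Consider a curve $y^2=x(x^2+N\alpha x+m^2\alpha\beta)$. A representation $N=r^2+r'^2$ gives two points on it whenever $(rr')^2\alpha-m^2\beta$ is a square $Y^2$. Multiple representations as a sum of two squares were used by Fermigier \cite{Fe} to construct curves of high rank with a point of order $2$.

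With two representations, $(Y_1:Y_2)$ ranges over a line, and the resulting surface has the same singular fibres as Zywina's example of rank $4$. With three, $(Y_1:Y_2:Y_3)$ ranges over a conic. The singular fibres then lie at the twelve rational points
$$Y_i=\pm1,\qquad Y_i=\pm r_ir_i',\qquad Y_i=\pm(r_i^2-r_i'^2).$$
A fourth representation would give a base of genus one, where no theorem on prime values is available.

We stay on the conic, and obtain a seventh section from the conditions $r_1r_2=r_3r_3'$ and $N=r_1^2+r_2^2+w^2$. Writing $f=r_1$ and $g=r_2$, we then need
$$w^2+f^2,\qquad w^2+g^2,\qquad w^2+(f+g)^2,\qquad w^2+(f-g)^2$$
to be squares. This system was considered by Leech \cite{Le}; see also the discussion of rational distances in \cite{Gu}. We use its known solution $(w,f,g)=(120,209,182)$.

\subsection{Organization}
Section 2 fixes notation. Section 3 exhibits seven independent points on \eqref{family}. Section 4 states the general Selmer bound and deduces Theorem \ref{main} from it. The bound is proved in Sections 5 and 6, which choose the fibres and carry out the descent. Section 7 gives an application to rank $8$. Appendix A contains the local computations, and Appendix B states the result we need about primes.

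\section{Notation}
Implied constants may depend on the family of curves. For a field $K$, we regard $K^\times/K^{\times2}$ as a vector space over $\mathbb{F}_2$, and we write $x\sim y$ if $xy\in K^{\times 2}$. The Hilbert symbol at a place $\nu$ of $\Q$ is $(\cdot,\cdot)_\nu$. For a positive odd integer $h$ we put $h^*=(-1)^{(h-1)/2}h$. Quadratic reciprocity then reads
\begin{equation}\label{qr}
\leg{h^*}{p}=\leg{p}{h}\qquad\text{for odd primes }p\nmid h.
\end{equation}

Let $K$ have characteristic zero, let $a,b\in K$, put $c=a^2-4b$, and suppose $bc\ne0$. The curves
$$E\colon y^2=x(x^2+ax+b),\qquad E'\colon y^2=x(x^2-2ax+c)$$
are related by dual $2$-isogenies $\phi\colon E\to E'$ and $\hat\phi\colon E'\to E$. There is a homomorphism $\delta\colon E(K)\to K^\times/K^{\times2}$ with kernel $\hat\phi(E'(K))$. It sends an affine point $(x,y)$ to the class of $x$ or of $x^2+ax+b$, whichever is nonzero; the two agree if both are. The analogous map $\delta'$ on $E'(K)$ has kernel $\phi(E(K))$. If $K$ is finitely generated over $\Q$, then the group $E(K)$ is finitely generated, and
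\begin{equation}\label{rank}
\rank E(K)+2=\dim\delta(E(K))+\dim\delta'(E'(K)).
\end{equation}
See \cite[X.4]{Si} and \cite[\S3]{Z2}.

When $K=\Q$, let $\Sel$ be the group of square classes lying in $\delta(E(\Q_\nu))$ for every $\nu$, and define $\Sel'$ using $\delta'$. We represent their elements by squarefree integers. The quotients $\Sel/\delta(E(\Q))$ and $\Sel'/\delta'(E'(\Q))$ are $\Sha(E')[\hat\phi]$ and $\Sha(E)[\phi]$, so
\begin{equation}\label{sha}
\dim\Sha(E)[\phi]+\dim\Sha(E')[\hat\phi]=\dim\Sel+\dim\Sel'-2-\rank E(\Q).
\end{equation}
Since $\hat\phi\phi$ and $\phi\hat\phi$ are multiplication by $2$, the left side bounds both $\dim\Sha(E)[2]$ and $\dim\Sha(E')[2]$.

A \emph{split family} is a pair of forms $a,b\in\Z[u,v]$ of degrees $2k$ and $4k$ such that
\begin{itemize}
\item each of $b$ and $c=a^2-4b$ is a product of $4k$ pairwise non-proportional linear forms over $\Q$;
\item $b$ and $c$ are not proportional.
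\end{itemize}
The forms $b$ and $c$ may have common factors. Let $L_1,\dots,L_n$ be primitive integral forms representing the distinct linear factors of $bc$, and let $\zeta_i\in\Z^2$ be a primitive zero of $L_i$. Let $\cB$ and $\cC$ be the sets of $i$ for which $L_i$ divides $b$ and $c$ respectively. Both $\cB\setminus\cC$ and $\cC\setminus\cB$ are nonempty. Write $L_I=\prod_{i\in I}L_i$, and define
\begin{align*}
G&=\{I\subseteq\cB: |I|\text{ is even and }L_I(\zeta_j)\sim L_I(\zeta_{j'})\text{ for all }j,j'\in\cC\setminus\cB\},\\
G'&=\{I\subseteq\cC: |I|\text{ is even and }L_I(\zeta_j)\sim L_I(\zeta_{j'})\text{ for all }j,j'\in\cB\setminus\cC\}.
\end{align*}
These are groups under symmetric difference, and they do not depend on the signs of the $L_i$ or the $\zeta_j$. For $z\in\Z^2$ with $b(z)c(z)\ne0$, we write $E_z$, $E_z'$, $\Sel_z$ and $\Sel_z'$ for the objects attached to $a(z)$ and $b(z)$. Finally, $|z|$ is the maximum norm.

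\section{Seven Independent Points}
Put $w=120$, $f=209$, $g=182$, and
$$N=f^2+g^2+w^2=91205,\qquad m=fg=38038.$$
Then \eqref{family} is the curve $E$ with $a=N\alpha$ and $b=m^2\alpha\beta$. Let $\theta=2uv$ and $Z_\pm=391u^2\pm27v^2$. From $\alpha=391^2u^4-153610u^2v^2+27^2v^4$ we find
\begin{equation}\label{ids}
\alpha+f^2\theta^2=Z_+^2,\qquad \alpha+g^2\theta^2=Z_-^2,\qquad \alpha-w^2\theta^2=\beta.
\end{equation}
Also $c=\alpha\gamma$, where
\begin{equation}\label{gamma}
\gamma=N^2\alpha-4m^2\beta=9\,(409^2u^2-123^2v^2)(16031^2u^2-3681^2v^2).
\end{equation}
To verify \eqref{gamma}, note that $N-2m=123^2$, $N+2m=409^2$, $3\cdot16031=123\cdot391$ and $3\cdot3681=27\cdot409$. Hence the coefficients of $u^4$ and of $v^4$ agree, and both sides equal $(480m)^2$ at $(1,1)$. The twelve linear factors of $\alpha\beta\gamma$ are pairwise non-proportional, so \eqref{family} is a split family with $n=12$.

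\begin{proposition}\label{seven}
The curve \eqref{family} has rank at least $7$ over $\Q(u,v)$.
\end{proposition}

\begin{proof}
Define $r_i$, $r_i'$ and $Y_i$ by the table
$$\begin{array}{c|ccc}
i&r_i&r_i'&Y_i\\ \hline
1&209&218&fwZ_-\\
2&182&241&gwZ_+\\
3&266&143&mw\theta
\end{array}$$
In each row $r_i^2+r_i'^2=N$. The three values of $(r_ir_i')^2$ are $m^2+f^2w^2$, $m^2+g^2w^2$ and $m^2$. Therefore \eqref{ids} gives
$$(r_ir_i')^2\alpha-m^2\beta=Y_i^2.$$
It follows that $x^2+ax+b=-\alpha Y_i^2$ at $x=-r_i^2\alpha$, and that $x^2-2ax+c=(x-a)^2-4b=4\alpha Y_i^2$ at $x=(r_i+r_i')^2\alpha$. We obtain points
$$P_i=\bigl(-r_i^2\alpha,\ r_i\alpha Y_i\bigr)\in E,\qquad R_i=\bigl((r_i+r_i')^2\alpha,\ 2(r_i+r_i')\alpha Y_i\bigr)\in E'.$$
At $x=m^2\theta^2$ we have
$$x^2+ax+b=m^2\bigl(m^2\theta^4+(N-w^2)\alpha\theta^2+\alpha^2\bigr)=m^2(\alpha+f^2\theta^2)(\alpha+g^2\theta^2),$$
which gives one more point
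$$Q=\bigl(m^2\theta^2,\ m^2\theta Z_+Z_-\bigr)\in E.$$
We claim that $Q$ and the six points $P_i,\hat\phi(R_i)$ are independent. We check this over $K=\mathbb{C}(u,v)$.

Choose $\kappa$ with $\kappa^2=27/391$, and consider the automorphisms
$$\sigma\colon(u,v)\mapsto(-u,v),\qquad \tau\colon(u,v)\mapsto(\kappa v,\kappa^{-1}u)$$
of $K$. The first negates $\theta$ and fixes $Z_\pm$. The second negates $Z_-$ and fixes $\theta$ and $Z_+$. By \eqref{ids} both fix $a$ and $b$, so they act on $E(K)$ and $E'(K)$ and commute with $\hat\phi$. They multiply our points by the following signs:
$$\begin{array}{c|cccc}
&P_1,\hat\phi(R_1)&P_2,\hat\phi(R_2)&P_3,\hat\phi(R_3)&Q\\ \hline
\sigma&+&+&-&-\\
\tau&-&+&+&-
\end{array}$$
The four columns lie in different joint eigenspaces of $E(K)\otimes\Q$, so we may treat each separately.

Since $c$ is not a square in $K$, the only point of order $2$ in $E(K)$ is $(0,0)$. It is not divisible by $2$, since its image $b$ under $\delta$ is not a square. Thus $\delta$ maps the torsion of $E(K)$ to $\{1,\alpha\beta\}$. In the same way, $\delta'$ maps the torsion of $E'(K)$ to $\{1,\alpha\gamma\}$.

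If $P_i$ and $\hat\phi(R_i)$ were dependent, then $eP_i+e'\hat\phi(R_i)$ would be torsion for some coprime integers $e,e'$. Its image under $\delta$ is $\alpha^e$, so $e$ is even and $e'$ is odd. This torsion point is then the image under $\hat\phi$ of $\frac e2\phi(P_i)+e'R_i$, which is therefore torsion as well. But $\delta'$ sends the latter point to $\alpha$, a contradiction.

Finally, reduce modulo $u-v$. The curve becomes $y^2=x^3$, and $Q$ reduces to a smooth point other than the identity. The smooth points form the additive group of a field of characteristic zero \cite[III.2.5, VII.2.1]{Si}. Hence $Q$ has infinite order.
\end{proof}

\section{Reducing to a Selmer Bound}
The following statement contains all that we need about the fibres.

\begin{theorem}\label{selmer}
Fix a split family. For all large $X$, there are $\gg X^2\log^{-n}(X)$ primitive $z\in\Z^2$ with $|z|\le X$ and $b(z)c(z)\neq0$ such that
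$$\dim\Sel_z\le\dim G,\qquad \dim\Sel_z'\le\dim G',\qquad \rank E_z(\Q)\ge\rank E(\Q(u,v)).$$
\end{theorem}

To apply it, we bound $G$ and $G'$ for our family.

\begin{lemma}\label{groups}
For the family \eqref{family}, we have $\dim G\le5$ and $\dim G'\le4$.
\end{lemma}

\begin{proof}
The even subsets of $\cB$ form a space of dimension $7$, as do those of $\cC$. The vectors $(123,\pm409)$ are zeros of $\gamma$, so $G$ lies in the kernel of
$$I\mapsto L_I(123,409)\,L_I(123,-409)\in\Q^\times/\Q^{\times2}.$$
We compute
$$\begin{array}{c|cc|c}
L&L(123,409)&L(123,-409)&\text{class of product}\\ \hline
17u-v&2\cdot29^2&50^2&2\\
23u-27v&-6\cdot37^2&3\cdot68^2&-2\\
u-v&-2\cdot11\cdot13&2^2\cdot7\cdot19&-2\cdot7\cdot11\cdot13\cdot19
\end{array}$$
Pairing the first form with each of the others gives the independent classes $-1$ and $-7\cdot11\cdot13\cdot19$. Hence $\dim G\le7-2$.

Similarly, $(1,17)$ and $(27,23)$ are zeros of $\beta$, so $G'$ lies in the kernel of $I\mapsto L_I(1,17)L_I(27,23)$. Here
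$$\begin{array}{c|cc|c}
L&L(1,17)&L(27,23)&\text{class of product}\\ \hline
u+v&18&50&1\\
u-v&-16&4&-1\\
409u+123v&50^2&3\cdot68^2&3\\
391u-27v&-2^2\cdot17&12^2\cdot3\cdot23&-3\cdot17\cdot23
\end{array}$$
Pairing the first form with each of the others gives three independent classes. Hence $\dim G'\le7-3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{selmer}]
Apply Theorem \ref{selmer} to \eqref{family}. For the resulting $z$, Proposition \ref{seven} gives $\rank E_z(\Q)\ge7$, and Lemma \ref{groups} gives $\dim\Sel_z+\dim\Sel_z'\le9$. By \eqref{sha}, the rank is exactly $7$ and $\Sha(E_z)[2]=0$.

The invariant $j=256(a^2-3b)^3/(b^2c)$ is a rational function of $u/v$. It is nonconstant, since it has a pole at each zero of $\beta$. Each value of $j$ therefore arises from $O(1)$ primitive vectors $z$. Since $\max(|a(z)|^6,|b(z)|^3)\ll X^{24}$, it remains only to take $X$ to be a small constant times $H^{1/24}$.
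\end{proof}

\section{Choosing the Fibres}
Fix a split family for this section and the next. Let $S$ be a finite set of places containing $\infty$, every prime $p\le n$ (in particular $2$), the primes dividing the content of $b$ or of $c$, and the primes dividing any $L_i(\zeta_j)$ with $i\ne j$. Let $U\subset\Q^\times/\Q^{\times2}$ be generated by $-1$ and the primes in $S$. We first make the local conditions at $S$ as simple as possible.

\begin{lemma}\label{base}
After changing the signs of some $L_i$, there are a primitive $z_0\in\Z^2$, a nonempty open convex cone $\Omega\subset\mathbb{R}^2$, and positive integers $M_0,s_1,\dots,s_n$ composed of primes in $S$, with the following properties.
\begin{itemize}
\item[(1)] Each $L_i$ is positive on $\Omega$.
\item[(2)] $L_i(z_0)/s_i$ is an integer with no prime factor in $S$, and $ps_i\mid M_0$ for every prime $p\in S$.
\item[(3)] If $z\in\Omega\cap(z_0+M_0\Z^2)$, then $\delta(E_z(\Q_\nu))$ is trivial for all $\nu\in S$.
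\end{itemize}
\end{lemma}

\begin{proof}
For $\nu\in S$, consider the set of $z\in\Q_\nu^2$ for which $a(z)$ and $b(z)$ satisfy the hypotheses of Lemma \ref{trivial}. This set is open. It is invariant under scaling, because $a$ has degree $2k$ and $c$ has degree $4k$.

To see that it is nonempty, take $j\in\cC\setminus\cB$ and a vector $\xi$ with $L_j(\xi)\ne0$. Then $a(\zeta_j)^2=4b(\zeta_j)\ne0$, while $c(\zeta_j+t\xi)$ has a simple zero at $t=0$. For small $t\in\Q_\nu$, the square class of $a(\zeta_j+t\xi)$ is constant, and $c(\zeta_j+t\xi)$ takes arbitrarily small values in every square class. The Hilbert symbol is nondegenerate, so some small $t$ satisfies the hypotheses.

By weak approximation on $\mathbb{P}^1$, some primitive $z_0\in\Z^2$ lies in all these sets. Choose the signs so that $L_i(z_0)>0$, and let $s_i$ be the largest divisor of $L_i(z_0)$ composed of primes in $S$. Now take $\Omega$ to be a narrow cone around $z_0$, and $M_0$ to be a high power of the product of the primes in $S$.
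\end{proof}

Next we choose the auxiliary primes. Inside $\Q(u,v)^\times/\Q(u,v)^{\times2}$, define
$$V=\langle s_iL_i:i\in\cB\rangle,\qquad V'=U\cdot\langle L_i:i\in\cC\rangle.$$
We represent their elements by forms $F=\mu L_I$, where $\mu$ is an integer whose prime factors lie in $S$.

A \emph{test for $V$} is a triple $(\ell,j,\lambda)$, where $\ell\notin S$ is prime, $j\in\cC\setminus\cB$, and $\lambda$ is an integer prime to $\ell$. For $F\in V$, all prime factors of $F(\zeta_j)$ lie in $S$. A test therefore defines a character of $V$,
$$\chi_\ell(F)=\leg{F(\lambda\zeta_j)}{\ell}=\leg{\lambda}{\ell}^{\deg F}\leg{F(\zeta_j)}{\ell}.$$
A \emph{test for $V'$} is defined in the same way, with $j\in\cB\setminus\cC$. Let $V_0\subseteq V$ and $V_0'\subseteq V'$ be the common kernels of the characters of all tests.

\begin{lemma}\label{tests}
We have $\dim V_0\le\dim G$ and $\dim V_0'\le\dim G'$. Moreover, there are disjoint finite sets of primes $T$ and $T'$, with a test for $V$ attached to each $\ell\in T$ and a test for $V'$ attached to each $\ell'\in T'$, such that:
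\begin{itemize}
\item[(1)] the characters $\chi_\ell$, $\ell\in T$, form a basis of the dual of $V/V_0$;
\item[(2)] the characters $\chi_{\ell'}$, $\ell'\in T'$, form a basis of the dual of $V'/V_0'$;
\item[(3)] $\leg{\ell'}{\ell}=1$ for all $\ell\in T$ and $\ell'\in T'$.
\end{itemize}
\end{lemma}

\begin{proof}
By Dirichlet's theorem and quadratic reciprocity, there are infinitely many primes $\ell$ for which $\leg{\cdot}{\ell}$ takes prescribed values at $-1$ and at finitely many given primes.

Let $F=\mu L_I\in V_0$. The tests with $\lambda=1$ show that $F(\zeta_j)$ is a square for every $j\in\cC\setminus\cB$. A test with $\leg{\lambda}{\ell}=-1$ then shows that $|I|$ is even. Thus $I\in G$, and $I$ determines the square class of $\mu$. So $V_0$ embeds in $G$, and likewise $V_0'$ embeds in $G'$.

By the definition of $V_0$ and $V_0'$, the characters of tests span the two dual spaces, so we can select bases from among them. The character of a test depends only on $j$, on $\leg{\lambda}{\ell}$, and on the restriction of $\leg{\cdot}{\ell}$ to $U$. We may therefore realize the basis for $V'$ with distinct primes, forming $T'$. We then realize the basis for $V$ with distinct primes outside $T'$, prescribing (3) as well.
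\end{proof}

Let $q_i$ be the product of the primes in $T\cup T'$ whose test has $j=i$. We call $z\in\Z^2$ \emph{good} if
\begin{itemize}
\item $z\in\Omega$ and $z\equiv z_0\pmod{M_0}$;
\item $z\equiv\lambda\zeta_j\pmod\ell$ for each of the chosen tests $(\ell,j,\lambda)$, $\ell\in T\cup T'$;
\item $L_i(z)=s_iq_ip_i$ for all $i$, where $p_1,\dots,p_n$ are distinct primes outside $S\cup T\cup T'$.
\end{itemize}

\begin{proposition}\label{count}
Good vectors are primitive. For large $X$, there are $\gg X^2\log^{-n}(X)$ of them with $|z|\le X$.
\end{proposition}

\begin{proof}
A prime dividing both coordinates of a good $z$ divides every $L_i(z)$, and so lies in $S$. It then divides $M_0$, and hence $z_0$, which is impossible.

Put $M=M_0\prod_{\ell\in T\cup T'}\ell^2$. Since the $L_j$ are primitive, we can choose $z_1\equiv z_0\pmod{M_0}$ such that $z_1\equiv\lambda\zeta_j\pmod\ell$ and $\ell^2\nmid L_j(z_1)$ for each chosen test. The affine forms
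$$\psi_i(\xi)=\frac{L_i(z_1+M\xi)}{s_iq_i}\qquad(\xi\in\Z^2)$$
have integer coefficients, and their linear parts are pairwise independent.

All values of $\psi_i$ are prime to $M$. At the primes in $S$ this follows from Lemma \ref{base}(2). At the primes in $T\cup T'$ it follows from the choice of $z_1$, since $\ell\nmid L_i(\zeta_j)$ for $i\ne j$. If $p\nmid M$, then $p>n$, and each $\psi_i$ vanishes on a single line in $\mathbb{F}_p^2$. These $n$ lines cannot cover the plane. Thus there is no local obstruction.

The conditions $z_1+M\xi\in\Omega$ and $|z_1+M\xi|\le X$ define a convex region of area $\gg X^2$, on which every $\psi_i$ is positive. By Theorem \ref{gtz}, it contains $\gg X^2\log^{-n}(X)$ integer points at which all the $\psi_i$ are prime. Two of these primes coincide for only $O(X)$ points. The remaining points give good vectors $z=z_1+M\xi$.
\end{proof}

\section{Controlling the Selmer Groups}
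Let $z$ be good. The primes outside $S$ which divide $b(z)$ and $c(z)$ form the sets
$$\Pi_b=\{p_i:i\in\cB\}\cup T',\qquad \Pi_c=\{p_i:i\in\cC\}\cup T$$
respectively, and each occurs to the first power. Lemma \ref{local} shows that elements of $\Sel_z$ divide $b(z)$, that elements of $\Sel_z'$ divide $c(z)$, and that
\begin{align}
\leg dp&=1\quad\text{if }d\in\Sel_z,\ p\in\Pi_c,\ p\nmid d,\label{locb}\\
\leg dp&=1\quad\text{if }d\in\Sel_z',\ p\in\Pi_b,\ p\nmid d.\label{locc}
\end{align}
The congruences defining a good vector give $\chi_\ell(F)=\leg{F(z)}{\ell}$ for each chosen test.

\begin{proposition}\label{first}
The group $\Sel_z$ embeds in $V_0$.
\end{proposition}

\begin{proof}
Let $d\in\Sel_z$. By Lemma \ref{base}(3), $d$ is a square at every place in $S$. It is therefore a positive product of primes in $\Pi_b$. For $i\in\cB$ we have $s_iL_i(z)\sim q_ip_i$, where $q_i$ is composed of primes in $T'$. Hence we can write uniquely
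$$d\sim F(z)\,h,$$
where $F\in V$ and $h$ is a product of distinct primes in $T'$. The map $d\mapsto F$ is a homomorphism.

For $\ell\in T$, equation \eqref{locb} and Lemma \ref{tests}(3) give
$$1=\leg d\ell=\chi_\ell(F)\leg h\ell=\chi_\ell(F).$$
By Lemma \ref{tests}(1), it follows that $F\in V_0$.

It remains to prove injectivity. Suppose that $F=1$, so that $h\in\Sel_z$. Since $h$ is a square at every place in $S$, we have $h\equiv1\pmod8$ and $\leg hp=1$ for every odd prime $p\in S$. By \eqref{locb}, also $\leg hp=1$ for every $p\in\Pi_c$. By reciprocity, the Jacobi symbol $\leg{\cdot}{h}$ is trivial at $-1$ and at all primes in $S\cup\Pi_c$. For any $F'\in V'$, the integer $F'(z)$ is a product of such factors. Thus
$$\prod_{\ell'\mid h}\chi_{\ell'}(F')=\leg{F'(z)}{h}=1\qquad\text{for all }F'\in V'.$$
The characters $\chi_{\ell'}$ are independent by Lemma \ref{tests}(2), so $h=1$.
\end{proof}

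\begin{proposition}\label{second}
The group $\Sel_z'$ embeds in $V_0'$.
\end{proposition}

\begin{proof}
Let $d\in\Sel_z'$. Since $d\mid c(z)$, we can write uniquely
$$d\sim F'(z)\,h^*,$$
where $F'\in V'$ and $h$ is a product of distinct primes in $T$. Again $d\mapsto F'$ is a homomorphism. For $\ell'\in T'$, equation \eqref{qr} and Lemma \ref{tests}(3) give $\leg{h^*}{\ell'}=\leg{\ell'}{h}=1$. Hence \eqref{locc} gives $\chi_{\ell'}(F')=1$, and so $F'\in V_0'$.

Suppose that $F'=1$, so that $h^*\in\Sel_z'$. By \eqref{qr} and \eqref{locc}, we have $\leg ph=\leg{h^*}{p}=1$ for all $p\in\Pi_b$. For any $F\in V$, the integer $F(z)$ is, up to the square of an $S$-unit, a positive product of primes in $\Pi_b$. Thus
\begin{equation}\label{relation}
\prod_{\ell\mid h}\chi_\ell(F)=\leg{F(z)}{h}=1\qquad\text{for all }F\in V.
\end{equation}
The characters $\chi_\ell$ are independent by Lemma \ref{tests}(1), so $h=1$.
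\end{proof}

Lastly, we check that the descent classes of the generic fibre survive specialization.

\begin{lemma}\label{special}
Let $K=\Q(u,v)$. Every class in $\delta(E(K))$ or $\delta'(E'(K))$ has a representative $F=\mu L_I$ with $\mu\in U$. For all but $O(X)$ good $z$ with $|z|\le X$, the map $F\mapsto F(z)$ embeds $\delta(E(K))$ in $\delta(E_z(\Q))$, and $\delta'(E'(K))$ in $\delta'(E_z'(\Q))$.
\end{lemma}

\begin{proof}
The first claim is Lemma \ref{local}(1) for the ring $\Z[u,v]$. For each of the finitely many $F\in\delta(E(K))$ other than the classes of $1$ and $b$, fix a point $(F\rho^2,y)\in E(K)$ with $\rho\in K^\times$. Away from a fixed curve in the $z$-plane, $\rho(z)$ and $y(z)$ are defined and $\rho(z)\ne0$, so $F(z)\in\delta(E_z(\Q))$. The excluded curve contains $O(X)$ integer points with $|z|\le X$. The classes of $1$ and $b(z)$ always lie in $\delta(E_z(\Q))$.

If $F(z)$ is a square, then its valuations at the $p_i$ show that $I$ is empty, and hence $\mu$ is a square. This proves injectivity. The same argument applies to $E'$.
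\end{proof}

Propositions \ref{first} and \ref{second}, with Lemma \ref{tests}, give the two Selmer bounds in Theorem \ref{selmer} for every good $z$. Lemma \ref{special} and \eqref{rank} give the lower bound on the rank for all but $O(X)$ of them. Together with Proposition \ref{count}, this proves Theorem \ref{selmer}, and hence Theorem \ref{main}.

\section{An Application to Rank Eight}
One further auxiliary prime adds exactly one Selmer class. This is analogous to the passage from rank $2$ to conditional rank $3$ described in \cite{Z1}.

\begin{theorem}\label{eight}
There are infinitely many elliptic curves over $\Q$, with distinct $j$-invariants, which have rank at least $7$ and $2^\infty$-Selmer corank exactly $8$. Any such curve with $\Sha(E)[2^\infty]$ finite has rank exactly $8$.
\end{theorem}

\begin{proof}
Work with the family \eqref{family}. Choose a prime $\ell_0\notin S\cup T\cup T'$ such that $\leg{\cdot}{\ell_0}$ is trivial on $U$ and on $T'$. Add $\ell_0$ to $T$, with the test $(\ell_0,j,1)$ for some $j\in\cC\setminus\cB$. The character $\chi_{\ell_0}$ is trivial.

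The independence of the characters $\chi_\ell$, $\ell\in T$, was used only in the last line of the proof of Proposition \ref{second}. So Propositions \ref{count} and \ref{first} and Lemma \ref{special} remain valid, while \eqref{relation} now gives $h\in\{1,\ell_0\}$. By Lemma \ref{groups}, every good $z$ satisfies
$$\dim\Sel_z+\dim\Sel_z'\le10.$$

We claim that $\ell_0\in\Sel_z'$. For $i\in\cB$ we have
$$\leg{p_i}{\ell_0}=\leg{q_ip_i}{\ell_0}=\chi_{\ell_0}(s_iL_i)=1.$$
Also $\ell_0\equiv1\pmod8$. By reciprocity, $\ell_0$ is therefore a square at every place in $S\cup\Pi_b$. At any other prime $p$, each class in $\delta(E_z(\Q_p))$ is represented by a unit $e$, by Lemma \ref{local}(1). If $p\ne\ell_0$, then $(e,\ell_0)_p=1$ because $p$ is odd. If $p=\ell_0$, then $(e,\ell_0)_p=(e,c(z))_p=1$ by Lemma \ref{local}(2). The claim now follows from Lemma \ref{duality}.

Now take $z$ outside the exceptional set of Lemma \ref{special}. By that lemma, \eqref{rank} and Proposition \ref{seven}, we have $\rank E_z(\Q)\ge7$, and classes of the form $\mu L_I(z)$ with $\mu\in U$ contribute at least $9$ to $\dim\Sel_z+\dim\Sel_z'$. The class of $\ell_0$ is not of this form, since the valuations at the $p_i$ would force $I$ to be empty. The sum of the dimensions is therefore exactly $10$, and \eqref{sha} becomes
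$$\dim\Sha(E_z)[\phi]+\dim\Sha(E_z')[\hat\phi]=8-\rank E_z(\Q)\in\{0,1\}.$$

If this number is $0$, the rank is $8$ and $\Sha(E_z)[2]=0$. If it is $1$, then one of $E_z$ and $E_z'$ has $\Sha[2]$ of order $2$. The Cassels pairing is alternating, and it is nondegenerate on $\Sha[2^\infty]$ modulo its divisible part \cite{Ca}. Hence that curve has $\Sha[2^\infty]\cong\Q_2/\Z_2$. Selmer corank is invariant under isogeny, so in both cases $E_z$ has corank $8$. As before, these curves have infinitely many $j$-invariants.
\end{proof}

\begin{remark}
We have not produced an eighth point on these curves. The conclusion that their rank is $8$ depends on the finiteness of $\Sha[2^\infty]$.
\end{remark}

\appendix

\section{Local Conditions}
We keep the notation of Section 2, so $bc\ne0$ throughout.

\begin{lemma}\label{local}
\leavevmode
\begin{itemize}
\item[(1)] Suppose that $a$ and $b$ lie in a unique factorization domain with fraction field $K$. Then every class in $\delta(E(K))$ is represented by a squarefree divisor of $b$, and every class in $\delta'(E'(K))$ by a squarefree divisor of $c$.
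\item[(2)] Let $K=\Q_\nu$. Then $(d,c)_\nu=1$ for all $d\in\delta(E(K))$, and $(d,b)_\nu=1$ for all $d\in\delta'(E'(K))$.
\end{itemize}
\end{lemma}

\begin{proof}
Passing from $E$ to $E'$ replaces $(b,c)$ by $(c,16b)$, so it suffices to treat $E$.

(1) The point $(0,0)$ maps to $b$. Let $(x,y)$ be a point with $x\ne0$, and let $\pi\nmid b$ be prime. If $v_\pi(x)>0$, then $2v_\pi(y)=v_\pi(x)$. If $v_\pi(x)<0$, then $2v_\pi(y)=3v_\pi(x)$. Hence $v_\pi(x)$ is always even.

(2) We may assume that $c$ is not a square. Then $x^2+ax+b=(x+a/2)^2-c/4$ is a nonzero norm from $K(\sqrt c)$.
\end{proof}

For each place $\nu$, fix $0<\eta_\nu\le1$ such that $1+t\in\Q_\nu^{\times2}$ whenever $|t|_\nu<\eta_\nu$.

\begin{lemma}\label{trivial}
Let $a,b\in\Q_\nu$ satisfy $bc\neq 0$ and $|c|_\nu<\eta_\nu^3|a|_\nu^2$. Suppose that either $-2a$ is a square or $(-2a,c)_\nu=-1$. Then $\delta(E(\Q_\nu))$ is trivial.
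\end{lemma}

\begin{proof}
Let $(x,y)\in E(\Q_\nu)$. If $|2x+a|_\nu\ge\eta_\nu|a|_\nu$, then
$$4(x^2+ax+b)=(2x+a)^2\left(1-\frac{c}{(2x+a)^2}\right)$$
is a nonzero square. Otherwise
$$x=-\frac a2\left(1-\frac{2x+a}{a}\right)\sim-2a.$$
In this case Lemma \ref{local}(2) gives $(-2a,c)_\nu=1$, so $-2a$ is a square by hypothesis.
\end{proof}

The last statement is Tate's local duality for the isogeny $\phi$; see \cite[I.3]{Mi}. It is needed only in Section 7.

\begin{lemma}\label{duality}
For $a,b\in\Q_p$, the group $\delta'(E'(\Q_p))$ is the annihilator of $\delta(E(\Q_p))$ under the Hilbert symbol.
\end{lemma}

\section{Linear Equations in Primes}
The following is the two-variable case of the main theorem of Green and Tao \cite{GT1}. The two conjectures assumed there were proved in \cite{GT2} and \cite{GTZ}.

\begin{theorem}[Green--Tao--Ziegler]\label{gtz}
Let $\psi_1,\dots,\psi_n\colon\Z^2\to\Z$ be nonconstant affine forms whose linear parts are pairwise linearly independent. Suppose that for every prime $p$ there is $\xi\in\Z^2$ with $p\nmid\psi_1(\xi)\cdots\psi_n(\xi)$. Then there is $\mathfrak{S}>0$ such that
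$$\#\{\xi\in D\cap\Z^2:\psi_1(\xi),\dots,\psi_n(\xi)\text{ are prime}\}=\frac{\mathfrak{S}\cdot\operatorname{area}(D)+o(X^2)}{\log^n(X)}$$
as $X\to\infty$, uniformly over convex sets $D\subseteq[-X,X]^2$ on which all the $\psi_i$ are positive.
\end{theorem}

\end{document}
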